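\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{togglethm}{Toggle Theorem~\ref{thm:toggle}}
\newtheorem*{toruscor}{Mapping Torus Corollary~\ref{cor:torus}}
\newtheorem*{linearthm}{Linear Volume Theorem~\ref{thm:linear}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\HH{\mathbb H}
\newcommand\OO{\mathcal O}
\newcommand\GG{\mathcal G}
\newcommand\LL{\mathcal L}
\newcommand\Ex{\mathbf E}
\newcommand\vol{\textnormal{vol}}
\newcommand\PSL{\textnormal{PSL}}

\begin{document}

\title{Counting cocycles and the volume of random geodesic complements}
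\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed geodesic on a hyperbolic surface lifts to a knot in the unit tangent bundle. We show that for a typical closed geodesic of length $\ell$, the complement of this knot has volume of order $\ell$. This holds on every orientable hyperbolic surface or orbifold of finite area, and in particular for modular knots. Thus the upper bound of Bergeron--Pinsky--Silberman has the right order of magnitude for almost all geodesics.

The main step is a deterministic inequality for pseudo-Anosov flows: volume is at least $v_3/4$ times the number of toggle tetrahedra in the veering triangulation. As a corollary we get a combinatorial lower bound for the volume of a pseudo-Anosov mapping torus, with a constant independent of the fiber.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper estimates hyperbolic volume from below by counting local patterns. We build a bounded $3$-cocycle out of an arbitrarily large family of patterns, in such a way that its norm does not depend on the size of the family. We then show that a long random geodesic exhibits the relevant pattern a linear number of times.

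\subsection{Volumes of geodesic complements}

Let $\Sigma$ be an orientable hyperbolic surface or orbifold of finite area. A primitive oriented closed geodesic $\gamma$ determines a periodic orbit $\hat\gamma$ of the geodesic flow on $T^1\Sigma$. For the modular orbifold these are the {\em modular knots} of Ghys \cite{Ghys}. When $\gamma$ is filling, $T^1\Sigma-\hat\gamma$ is hyperbolic, by Foulon--Hasselblatt \cite{FH}. We write $\vol(\gamma)$ for its volume, or in general for the total volume of its hyperbolic pieces.

Bergeron--Pinsky--Silberman \cite{BPS} proved that $\vol(\gamma)\le C\ell(\gamma)$, where $\ell$ is length and $C$ depends only on $\Sigma$. The reverse inequality fails for special families of geodesics, and the problem is to decide whether it holds for typical ones. Linear growth was observed numerically by Brandts--Pinsky--Silberman \cite{BrPS}, for the modular links attached to real quadratic fields. Rodr\'iguez-Migueles \cite{RM} gave a lower bound in terms of the arcs that $\gamma$ cuts out in pairs of pants, and constructed geodesics whose volume grows at least like $\ell/\log\ell$. Cremaschi--Krifka--Mart\'inez-Granado--Vargas Pallete \cite{CKMV} combined his bound with multiple mixing to get a sublinear lower bound for random geodesics. As far as we know, linear growth had not been established for any sequence of closed geodesics on a fixed surface.

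\subsection{Counting functions as certificates}

Our strategy is taken from Calegari--Maher \cite{CM}, who showed that a random homologically trivial element of length $n$ in a hyperbolic group has stable commutator length of order $n/\log n$. Their lower bound uses a quasimorphism made from the element itself, which counts copies of its own subwords of logarithmic length. The family of subwords is large, but the defect is bounded independently of the family, since only boundedly many disjoint copies can pass near the center of a triangle (compare \cite{EF}). The statistics of coincidences at scale $\log n$ show that the value of the quasimorphism is large, and duality finishes the argument.

We follow the same plan one dimension higher, where the quantity dual to bounded cocycles is simplicial volume. Our patterns consist of four strands of $\gamma$ which run together for time about $\log\ell$, in a prescribed relative position. To get $\ell$ instead of $\ell/\log\ell$, we must let the patterns overlap heavily along $\gamma$. So disjointness cannot be the reason that the cocycle is bounded. Its replacement is Lemma~\ref{lem:unique}, which is the main new point.

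\subsection{Veering triangulations and volume}

The patterns we count are the {\em toggle} (or {\em hinge}) tetrahedra of the veering triangulations of Agol \cite{Agol} and Gu\'eritaud \cite{Gue}. For bundles with fiber a once-punctured torus or a four-punctured sphere, the number of toggles is comparable to the volume, by Gu\'eritaud and Futer \cite{GF}. Their proof uses angle structures on a geometric triangulation, whereas veering triangulations are generically not geometric \cite{FTW}. For other fibers there are the lower bounds of Brock \cite{Brock} and Futer--Schleimer \cite{FS}, whose constants depend on the fiber.

Two other precedents should be mentioned. Franceschini--Frigerio--Pozzetti--Sisto \cite{FFPS} constructed combinatorial volume cocycles, by a different method which uses relative hyperbolicity. Also, the planar configuration underlying a toggle appears in the theory of binary search trees, as the {\em z-rectangle} with which Lecomte--Weinstein \cite{LW} characterize Wilber's funnel bound.

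\subsection{Summary of results}

In \S~\ref{sec:background} we review orbit spaces, veering triangulations and simplicial volume. In \S~\ref{sec:cocycle} we construct the counting cocycle and prove the following. Here $\|\cdot\|$ is simplicial volume, which for a hyperbolic manifold is the volume divided by $v_3=1.0149\ldots$.

\begin{togglethm}
Let $M$ be a closed oriented $3$-manifold with a pseudo-Anosov flow. Let $\Gamma'$ be a finite nonempty set of closed orbits which contains the singular orbits and kills perfect fits, and let $\Gamma\subset\Gamma'$ be any subset. Let $h$ be the number of toggles in the veering triangulation of $M-\Gamma'$ each of whose vertices lies on $\Gamma$ or on a singular orbit. Then
$$\|M-\Gamma\|\ge h/4.$$
\end{togglethm}

When $\Gamma=\Gamma'$, every toggle is counted. The case $\Gamma=\emptyset$ gives a bound for closed manifolds.

\begin{toruscor}
Let $f$ be an orientation-preserving pseudo-Anosov homeomorphism of a closed or punctured surface, and let $h$ be the number of toggles in its veering triangulation. Then the mapping torus of $f$ has volume at least $v_3h/4$.
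\end{toruscor}

In \S~\ref{sec:random} we count patterns along random geodesics, and in \S~\ref{sec:volume} we deduce the main theorem.

\begin{linearthm}
Let $\Sigma$ be an orientable hyperbolic surface or orbifold of finite area. There are constants $C_1,C_2>0$ so that the proportion of primitive closed geodesics of length at most $L$ which satisfy
$$C_1\ell(\gamma)\le\vol(\gamma)\le C_2\ell(\gamma)$$
tends to $1$ as $L\to\infty$.
\end{linearthm}

The upper bound is that of \cite{BPS}, and the lower bound is what we prove.

\section{Flows and veering triangulations}\label{sec:background}

The material in this section is standard. References are \cite{FM} for orbit spaces, \cite{LMT}, \S~4 and \cite{Tsang}, \S~2 for veering triangulations, and \cite{Gromov,Thurston} for simplicial volume.

\subsection{Orbit spaces}

Let $M$ be a closed oriented $3$-manifold with a pseudo-Anosov flow; Anosov flows are allowed. The space $\OO$ of orbits in the universal cover is an oriented plane, and $\widetilde M\cong\OO\times\R$. The stable and unstable foliations descend to transverse singular foliations of $\OO$, which we call {\em vertical} and {\em horizontal}.

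Fix finite sets of closed orbits $\Gamma\subset\Gamma'$, where $\Gamma'$ contains the singular orbits. The lifts of $\Gamma'$ form a closed discrete subset of $\OO$, whose elements we call {\em marked points}.

Delete from $\OO$ the lifts of $\Gamma$, pass to the universal cover, and fill in each lifted puncture with a branch point of infinite order. Call the result $P$. The group $G=\pi_1(M-\Gamma)$ acts on $P$, preserving its orientation and both lifted foliations. Let $V\subset P$ be the preimage of the set of marked points; its elements are also called marked.

The horizontal leaf through a point $p$ is denoted $\lambda(p)$. If $p$ is marked, $\lambda(p)$ is the union of all the horizontal rays starting at $p$. These rays are the {\em prongs} at $p$, and each of them includes $p$. We say that $p$ is {\em branching} if it has at least three horizontal prongs, i.e.\ if it lies over $\Gamma$ or over a singular orbit. A {\em half-space} of a leaf is a component of its complement. We use the following standard properties, which also hold with horizontal and vertical interchanged.

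\begin{enumerate}
\item[(P1)] A leaf contains at most one marked point.
\item[(P2)] A leaf with no marked point is a line with two half-spaces. The half-spaces of the leaf through a marked point correspond to the sectors between consecutive prongs, and the frontier of each is the union of those two prongs.
\item[(P3)] A horizontal leaf and a vertical leaf meet in at most one point.
\end{enumerate}

In particular, at a branching point the common frontier of two adjacent half-spaces is a {\em single} prong. This is the only way in which branching will be used.

A {\em rectangle} is an embedded copy of $[0,1]^2$, with no marked point in its interior, whose horizontal and vertical segments lie in horizontal and vertical leaves. We write $(x,y)$ for coordinates on it. By (P3), a horizontal leaf which meets a rectangle does so in exactly one full horizontal segment.

\begin{lemma}\label{lem:prongs}
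Let $p,q$ be marked points of a rectangle $R$, with $x(p)<x(q)$. Let $\rho$ be the prong which leaves $p$ to the right in $R$, and $\rho'$ the prong which leaves $q$ to the left in $R$. Then every vertical segment joining $\rho$ to $\rho'$ lies in $R$, in the region $x(p)\le x\le x(q)$.
\end{lemma}

\begin{proof}
Let $v$ be the vertical leaf through $p$. The prong $\rho'$ crosses $v$ exactly once, at the point $(x(p),y(q))$. The part of $\rho'$ before this crossing lies in the same half-space of $v$ as $\rho-\{p\}$, and the part after it lies in another half-space. A vertical segment is either contained in $v$ or disjoint from it. Hence the given segment meets $\rho'$ at a point $(x_0,y(q))$ of $R$ with $x(p)\le x_0\le x(q)$. By (P3) its other endpoint is $(x_0,y(p))$. Leaves are trees, so it is the segment of $R$ between these two points.
\end{proof}

\subsection{Veering triangulations}

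A rectangle is {\em maximal} if it has a marked point in the interior of each side. By (P1) it contains no other marked points. We call these four points its {\em vertices}. Given positively oriented coordinates, we denote the vertices on the top, bottom, left and right sides by $N,S,W,E$. There are two ways to assign these names, which differ by a half turn. A maximal rectangle is a {\em toggle} if the segments $NS$ and $WE$ have slopes of opposite signs.

One says that $\Gamma'$ {\em kills perfect fits} if every properly embedded foliated copy of $[0,1]^2-\{(1,1)\}$ in $\OO$ has a marked point in its interior. This property persists when $\Gamma'$ is enlarged. Every transitive flow has such a finite set $\Gamma'$; see \cite{Tsang}, \S~2.

\begin{theorem}[Agol--Gu\'eritaud; see \cite{LMT,Tsang}]\label{thm:AG}
Suppose $\Gamma'$ is nonempty, contains the singular orbits and kills perfect fits. Then $M-\Gamma'$ has a finite ideal triangulation, the {\em veering triangulation}, with the following properties.
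\begin{enumerate}
\item Its lifted tetrahedra correspond equivariantly and bijectively to the maximal rectangles, with ideal vertices corresponding to vertices.
\item The orderings $(N,S,W,E)$ orient the tetrahedra coherently.
\item A rectangle with marked points $p,q$ at opposite corners is contained in a unique maximal rectangle having $p,q$ on its vertical sides.
\end{enumerate}
\end{theorem}

We apply this in the cover of $M-\Gamma'$ with deck group $G$, so that the rectangles lie in $P$. Thus $G$ acts freely on the maximal rectangles of $P$, and the orbits correspond to the tetrahedra. Note that a half turn is an even permutation of the vertices, so the orientation in (2) is well defined.

\subsection{Simplicial volume}

For the interior of a compact oriented $3$-manifold $Y$ with empty or toral boundary, $\|\cdot\|$ denotes the $\ell^1$-seminorm of $[Y,\partial Y]$. It is additive under gluing along incompressible tori, does not increase under Dehn filling, vanishes on Seifert fibered spaces, and equals $\vol/v_3$ on hyperbolic manifolds.

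\begin{lemma}\label{lem:duality}
Let $\omega:V^4\to\R$ be an alternating $G$-invariant bounded cocycle. Then
$$\Bigl|\sum_Q\omega(N_Q,S_Q,W_Q,E_Q)\Bigr|\le\|\omega\|_\infty\,\|M-\Gamma\|,$$
where $Q$ runs over representatives of the $G$-orbits of maximal rectangles.
\end{lemma}

\begin{proof}
Let $Y$ be the exterior of $\Gamma$. It is a union of truncated tetrahedra and of solid tori around $\Gamma'-\Gamma$. Since $G$ acts freely on $\widetilde Y$, we can choose an equivariant function $F:\widetilde Y\to V$ as follows. Each boundary component, and each component of the preimage of the solid tori, goes to its own marked point. Every other point goes to a vertex of the smallest ideal simplex containing it.

Lifting a singular simplex and applying $F$ and then $\omega$ to its vertices defines a singular cocycle on $Y$, of norm at most $\|\omega\|_\infty$. It vanishes on simplices in $\partial Y$ or in the solid tori. Its value on $[Y,\partial Y]$ is therefore bounded by the right hand side.

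To compute this value, triangulate $Y$ compatibly with its decomposition. On each truncated tetrahedron $F$ is a Sperner labeling, so the signed number of small simplices which receive all four labels is $1$. This gives the sum on the left.
\end{proof}

\section{Counting cocycles}\label{sec:cocycle}

Throughout this section $\Gamma'$ satisfies the hypotheses of Theorem~\ref{thm:AG}.

\subsection{Pinwheels}

\begin{definition}
A {\em pinwheel} is a maximal rectangle $R\subset P$ whose vertices are all branching, together with one of the two ways of naming them, such that
$$x(N)<x(S)\quad\text{and}\quad y(W)<y(E).$$
\end{definition}

These inequalities are unaffected by a half turn. So each toggle of this chirality with branching vertices gives two pinwheels.

Given a pinwheel $R$, let $\rho_N$ be the prong which leaves $N$ to the right along the top side. Let $\rho_S$ be the prong which leaves $S$ to the left along the bottom side, and let $\rho_W$ be the prong which leaves $W$ to the right across $R$. We name three half-spaces:
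\begin{itemize}
\item $A$ is the half-space of $\lambda(N)$ which borders $\rho_N$ and is disjoint from $R$;
\item $B$ is the half-space of $\lambda(S)$ which borders $\rho_S$ and is disjoint from $R$;
\item $U$ is the half-space of $\lambda(W)$ which contains $N$.
\end{itemize}
The connected sets $A\cup\{N\}$ and $B\cup\{S\}$ miss $\lambda(W)$, so $A\subset U$ and $B\cap U=\emptyset$. Put
$$C=U-A,\qquad D=P-(U\cup B).$$
Then $A,B,C,D$ partition $P$. We call them the {\em zones} of $R$. Observe that $N\in C$ and $S\in D$.

\begin{definition}
Let $\omega_R:V^4\to\{0,\pm1\}$ be the alternating function which equals $1$ on $A\times B\times C\times D$, and vanishes whenever two arguments lie in the same zone. The {\em counting cocycle} is
$$\omega=\sum_R\omega_R,$$
where the sum is over all pinwheels in $P$.
\end{definition}

Each $\omega_R$ is a cocycle, since its coboundary is pulled back from an alternating function of five variables on a set with four elements. We show next that the sum is finite at every point, so that $\omega$ is an alternating $G$-invariant cocycle.

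\subsection{Bounding the norm}

\begin{lemma}[uniqueness]\label{lem:unique}
For any $a,b,c,d\in P$, there is at most one pinwheel with $a\in A$, $b\in B$, $c\in C$ and $d\in D$.
\end{lemma}

\begin{proof}
Let $R,R'$ be two such pinwheels, and use primes for the objects attached to $R'$.

Let $\LL$ be the set of horizontal leaves which have $a$ and $b$ in different half-spaces. For $\lambda\in\LL$, let $\lambda^+$ and $\lambda^-$ be the half-spaces containing $a$ and $b$ respectively. Any other leaf $\mu\in\LL$ lies in $\lambda^+$ or in $\lambda^-$, and we write $\lambda<\mu$ in the first case. This is a linear order. If $\lambda<\mu$, then $P-\lambda^+$ is connected, contains $b$ and misses $\mu$. Hence
\begin{equation}\label{eq:nested}
P-\lambda^+\subset\mu^-\quad\text{and}\quad\mu^+\subset\lambda^+ .
\end{equation}

The leaves which meet $R$ form the interval $[\lambda(S),\lambda(N)]$ of $\LL$, ordered by height. Moreover $A=\lambda(N)^+$, $B=\lambda(S)^-$ and $U=\lambda(W)^+$. The same holds for $R'$. Since both rectangles are positively oriented and both have $a$ above and $b$ below, their rightward directions agree along the common frontier of $\lambda^+$ and $\lambda^-$, for any $\lambda$ meeting both.

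For $p\in\{N,S,W\}$, the common frontier of $\lambda(p)^+$ and $\lambda(p)^-$ is exactly $\rho_p$, because $p$ is branching. Consequently:
\begin{equation}\label{eq:cross}
\text{a rectangle meeting both $\lambda(p)^+$ and $\lambda(p)^-$ meets $\lambda(p)$ only in $\rho_p$.}
\end{equation}

\smallskip
\noindent{\em Step 1: the heights interlace.}
If $\lambda(W)\ge\lambda(N')$, then $c\in U\subset A'$ by \eqref{eq:nested}, which is false. If $\lambda(W)<\lambda(S')$, then $d\in P-U\subset B'$, which is also false. By symmetry,
\begin{equation}\label{eq:interlace}
\lambda(S')\le\lambda(W)<\lambda(N')\quad\text{and}\quad\lambda(S)\le\lambda(W')<\lambda(N).
\end{equation}

\smallskip
\noindent{\em Step 2: $W=W'$.}
For this step we may suppose that $\lambda(S')\le\lambda(S)$. Then
$$\lambda(S')\le\lambda(S)<\lambda(W)<\lambda(N').$$
By \eqref{eq:cross}, the left side of $R'$ meets $\rho_W$. We claim that it also meets $\rho_S-\{S\}$. If $\lambda(S')<\lambda(S)$, then \eqref{eq:cross} shows that $R'\cap\lambda(S)$ is a nondegenerate segment of the leftward prong $\rho_S$, so its left endpoint is not $S$. If $\lambda(S')=\lambda(S)$, then $S'=S$ by (P1). In this case $\rho_{S'}=\rho_S$, and the lower left corner of $R'$ is the required point.

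By Lemma~\ref{lem:prongs}, applied to $W$ and $S$, the left side of $R'$ lies on the vertical leaf through a segment $x=x_0$ of $R$, where $0\le x_0<x(S)$. By \eqref{eq:interlace}, the leaf $\lambda(W')$ meets $R$ below the top side. So by (P3), $W'$ is a point $(x_0,y_0)$ of $R$ with $y_0<1$. The only marked point of $R$ with $x<x(S)$ and $y<1$ is $W$.

\smallskip
\noindent{\em Step 3: $N=N'$.}
If not, we may suppose that $\lambda(N')<\lambda(N)$. Since also $\lambda(S)<\lambda(W)<\lambda(N')$, statement \eqref{eq:cross} for $R'$ shows that $R\cap\lambda(N')\subset\rho_{N'}$. The left endpoint of this segment is the unique point where $\lambda(N')$ meets the vertical leaf through $W=W'$. That point is the upper left corner of $R'$, which does not lie on $\rho_{N'}$. This is a contradiction.

\smallskip
\noindent{\em Step 4: $R=R'$.}
The parts of $R$ and $R'$ between $\lambda(W)$ and $\lambda(N)$ have the same left side, and their bottom sides both run along $\rho_W$. So one contains the other. By the definition of a pinwheel, $E$ and $E'$ lie on the right sides of these two parts, at heights strictly between $\lambda(W)$ and $\lambda(N)$. Neither rectangle has a marked point in its interior, so the two parts are equal. Thus $R$ and $R'$ extend downward from the same top side, and one contains the other. Both are maximal, so they coincide.
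\end{proof}

\begin{proposition}\label{prop:norm}
At any point of $V^4$, at most eight of the $\omega_R$ are nonzero. Moreover $\|\omega\|_\infty\le4$.
\end{proposition}

\begin{proof}
Let $U,U'$ be half-spaces of horizontal leaves $\lambda,\lambda'$. We claim that they are nested, or disjoint, or cover $P$. If $\lambda'$ misses $U$, then the connected set $U$ is contained in $U'$ or disjoint from it. The case that $\lambda$ misses $U'$ is similar. Otherwise $\lambda'\subset U$ and $\lambda\subset U'$, and then the connected set $P-U$ lies in $U'$.

Fix four points. If $\omega_R$ is nonzero on them, the half-space $U$ of $R$ divides them into two pairs. By the claim, this unordered partition into pairs is the same for all such $R$. There are eight ways to assign the points to the zones so that one pair goes to $\{A,C\}$ and the other to $\{B,D\}$. Four of these have sign $+1$ and four have sign $-1$. By Lemma~\ref{lem:unique}, each occurs for at most one pinwheel.
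\end{proof}

\subsection{Evaluating the cocycle}

\begin{lemma}\label{lem:evaluate}
For each pinwheel $R$, exactly one maximal rectangle $Q$ has a vertex in each zone of $R$. For this rectangle, $\omega_R(N_Q,S_Q,W_Q,E_Q)=1$.
\end{lemma}

\begin{proof}
Let $R_0$ be the part of $R$ with $x(N)\le x\le x(S)$. It has $N$ and $S$ at opposite corners, and contains no other marked points.

Suppose $Q$ has vertices $a\in A$ and $b\in B$. By \eqref{eq:cross}, we have $Q\cap\lambda(N)\subset\rho_N$ and $Q\cap\lambda(S)\subset\rho_S$. Neither segment is a side of $Q$, since $Q$ meets two half-spaces of each leaf. By Lemma~\ref{lem:prongs}, the closed band of $Q$ between these segments lies in $R_0$. The rest of $Q$ lies in $A\cup B$. So if $Q$ also has vertices in $C$ and $D$, they are $N$ and $S$, they lie on the vertical sides of $Q$, and the band is all of $R_0$.

By Theorem~\ref{thm:AG}(3), exactly one maximal rectangle contains $R_0$ in this way. In coordinates extending those of $R_0$, its top vertex lies in $A$, its bottom vertex lies in $B$, its left vertex is $N\in C$, and its right vertex is $S\in D$.
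\end{proof}

\begin{theorem}[Toggle Theorem]\label{thm:toggle}
Let $M$ be a closed oriented $3$-manifold with a pseudo-Anosov flow. Let $\Gamma'$ be a finite nonempty set of closed orbits which contains the singular orbits and kills perfect fits, and let $\Gamma\subset\Gamma'$ be any subset. Let $h$ be the number of toggles in the veering triangulation of $M-\Gamma'$ each of whose vertices lies on $\Gamma$ or on a singular orbit. Then
$$\|M-\Gamma\|\ge h/4.$$
\end{theorem}

\begin{proof}
Reversing the orientation exchanges the two chiralities of toggle. So we may assume that at least $h/2$ of the given toggles have the chirality of a pinwheel. Since $G$ acts freely on maximal rectangles, there are then at least $h$ orbits of pinwheels.

Write $\omega(Q)$ for $\omega(N_Q,S_Q,W_Q,E_Q)$. By equivariance and Lemma~\ref{lem:evaluate},
$$\sum_{Q\bmod G}\omega(Q)=\sum_{Q\bmod G}\ \sum_R\omega_R(Q)=\sum_{R\bmod G}\ \sum_Q\omega_R(Q)\ge h.$$
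Now apply Lemma~\ref{lem:duality} and Proposition~\ref{prop:norm}.
\end{proof}

\begin{corollary}\label{cor:torus}
Let $f$ be an orientation-preserving pseudo-Anosov homeomorphism of a closed or punctured surface, and let $h$ be the number of toggles in its veering triangulation. Then the mapping torus of $f$ has volume at least $v_3h/4$.
\end{corollary}

\begin{proof}
If the surface is closed, the suspension flow has no perfect fits. Take $\Gamma'$ to be the set of singular orbits, and $\Gamma=\emptyset$.

If there are punctures, fill each cusp of the mapping torus along a slope which meets the degeneracy slope at least three times. The flow extends to a pseudo-Anosov flow, by Fried \cite{Fried}. Take $\Gamma$ to be the set of cores, and $\Gamma'$ the set of all singular orbits. The flow on $M-\Gamma'$, and hence the veering triangulation, is unchanged.
\end{proof}

\begin{remark}
The total number of tetrahedra is an upper bound for $\|M-\Gamma'\|$, and hence for $\|M-\Gamma\|$. So Theorem~\ref{thm:toggle} determines the volume up to a bounded factor whenever the toggles it counts make up a definite proportion of the triangulation.
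\end{remark}

\section{Patterns on random geodesics}\label{sec:random}

Let $\Sigma=\Lambda\backslash\HH^2$, where $\Lambda$ is a lattice in $\PSL(2,\R)$. Let $X=\Lambda\backslash\PSL(2,\R)=T^1\Sigma$, with its invariant probability measure $\nu$. The geodesic flow is right multiplication by $a_t$, where $a_t$ acts on $\HH^2$ by $z\mapsto e^tz$. Implied constants in this section do not depend on the length parameter $L$.

\subsection{Cells}

Choose small disjoint closed intervals $I,J\subset\partial\HH^2$. On each geodesic from $I$ to $J$ choose a unit tangent vector, varying smoothly. This gives a square $\widetilde T\subset\PSL(2,\R)$. If the intervals are small enough, it projects to an embedded square $T\subset X$ transverse to the flow, whose return times are at least some $t_0>0$.

We identify $T$ with $I\times J$. A geodesic of $\Sigma$ crosses $T$ at $(\xi,\eta)$ exactly when it has a lift from $\xi$ to $\eta$. The flux of $\nu$ through $T$ has a smooth positive density.

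For large $L$, put $m=\lfloor\sqrt L\rfloor$, and divide $T$ by a regular grid into $m^2$ {\em cells}. Divide each cell by a $9\times9$ grid into {\em subcells}. The four subcells in positions
$$(2,4),\quad(4,8),\quad(6,2),\quad(8,6)$$
are the {\em targets}. Four points, one in each target, are in the relative position of the vertices $W,N,S,E$ of a pinwheel.

\begin{definition}
A cell is {\em good} for $z\in X$ if the orbit segment $za_{[0,L]}$ crosses it exactly four times, once in each target.
\end{definition}

\subsection{Quick returns}

Let $z$ be $\nu$-random, and put $u=(\log L)^2$. For cells $Z,Z'$, let $\kappa(Z,Z')$ be the probability that $za_{[0,L]}$ crosses $Z$, and then crosses $Z'$ within time $u$.

\begin{lemma}\label{lem:returns}
We have $\sum_{Z,Z'}\kappa(Z,Z')=O(Lu)$ and $\sum_Z\kappa(Z,Z)=O(u)$.
\end{lemma}

\begin{proof}
The segment crosses $T$ at most $O(L)$ times, and each crossing is followed by $O(u)$ others within time $u$. This gives the first estimate.

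For the second, it suffices to show that the set of points of $T$ which return to their own cell within time $u$ has area $O(u/L)$. Suppose $g\in\widetilde T$ returns to its cell at time $t\in[t_0,u]$. Then $ga_t=\alpha g'$ for some $\alpha\in\Lambda$ and some $g'\in\widetilde T$ within $O(1/m)$ of $g$. Hence $g^{-1}\alpha g=a_tv$, where $v$ is within $O(1/m)$ of the identity.

For large $m$ the M\"obius map $a_tv$ is hyperbolic. Its repelling fixed point is $O(1/m)$, and the reciprocal of its attracting fixed point is $O(e^{-t}/m)$. So the two endpoints of the geodesic through $g$ lie within $O(1/m)$ and $O(e^{-t}/m)$ of the respective fixed points of $\alpha$.

Fix $o\in\HH^2$. Then $t=d(o,\alpha o)+O(1)$, so the points $g$ associated to a given $\alpha$ have total area $O(e^{-d(o,\alpha o)}/m^2)$. There are $O(e^k)$ elements $\alpha\in\Lambda$ with $d(o,\alpha o)\in[k,k+1]$. Summing over $k\le u+O(1)$ gives area $O(u/m^2)$.
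\end{proof}

Call a pair of distinct cells $Z,Z'$ {\em tame} if $\kappa(Z,Z)$, $\kappa(Z,Z')$, $\kappa(Z',Z)$ and $\kappa(Z',Z')$ are all at most $L^{-1/2}$. By Lemma~\ref{lem:returns}, only $O(uL^{3/2})$ pairs are not tame.

\subsection{A Poisson estimate}

As in \cite{CKMV}, the dynamical input is multiple mixing.

\begin{theorem}[Bj\"orklund--Einsiedler--Gorodnik \cite{BEG}]\label{thm:mixing}
For each $r$ there are $\delta>0$ and a Sobolev norm $\mathcal S$ such that, for all $f_1,\dots,f_r\in C_c^\infty(X)$ and all $t_1,\dots,t_r\in\R$,
$$\int_X\prod_if_i(za_{t_i})\,d\nu(z)=\prod_i\int_Xf_i\,d\nu+O_r\Bigl(e^{-\delta\min_{i\ne j}|t_i-t_j|}\prod_i\mathcal S(f_i)\Bigr).$$
\end{theorem}

\begin{proposition}\label{prop:good}
There is $p>0$ such that, with probability tending to $1$ as $L\to\infty$, a $\nu$-random point has at least $pL$ good cells.
\end{proposition}

\begin{proof}
For a cell or subcell $Y$, let $\theta(Y)$ be the expected number of times that $za_{[0,L]}$ crosses $Y$. This is $L$ times the flux through $Y$, so it is bounded above and below by positive constants.

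Fix a tame pair $Z,Z'$, an integer $r$, and subcells $Y_1,\dots,Y_r$ of $Z\cup Z'$, with repetitions allowed. Consider the $r$-tuples of times in $[0,L]$, pairwise more than $u$ apart, at which the orbit crosses $Y_1,\dots,Y_r$ respectively. We claim that their expected number is $\prod_i\theta(Y_i)+o(1)$.

To see this, bound the indicator of each $Y_i$ above and below by nonnegative smooth functions whose integrals have relative error $O(1/L)$. Thicken these in the flow direction by a fixed bump function of integral $1$. The resulting functions on $X$ have Sobolev norms $L^{O(1)}$. Integrate Theorem~\ref{thm:mixing} over the allowed tuples of times, adjusting the cutoffs by $O(1)$ in either direction. These tuples have measure $(1+o(1))L^r$, and the total error from mixing is $L^{O(1)}e^{-\delta u}=o(1)$. This proves the claim.

Next we remove the separation condition. Let $n$ be the total number of crossings of $Z\cup Z'$. Crossings are at least $t_0$ apart, so among them there are $n/O(u)$ which are pairwise more than $u$ apart. The claim for $2r$ therefore gives $\Ex(n^{2r})=O(u^{2r})$. By tameness, the probability that two of the crossings are within time $u$ of each other is at most $4L^{-1/2}$. By Cauchy--Schwarz, this event contributes $O(u^rL^{-1/4})=o(1)$ to $\Ex(n^r)$.

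Thus every joint factorial moment of the crossing numbers of the subcells of $Z\cup Z'$ agrees, up to $o(1)$, with that of independent Poisson variables of means $\theta(Y)$. The error is uniform over tame pairs, and the means lie in a compact set. By the method of moments, the events that $Z$ and $Z'$ are good have covariance $o(1)$, and $Z$ is good with probability
$$e^{-\theta(Z)}\prod_{\text{targets }Y\subset Z}\theta(Y)+o(1),$$
which is bounded away from zero.

All but $o(L^2)$ pairs are tame. Hence the number of good cells has expectation at least $2pL$ for some $p>0$, and variance $o(L^2)$. Chebyshev's inequality completes the proof.
\end{proof}

\subsection{Closed geodesics}

Let $\GG(L)$ be the set of primitive oriented closed geodesics with length in $[L,L+1]$. By the prime geodesic theorem, $|\GG(L)|$ is comparable to $e^L/L$. Moreover, normalized length measure on the union of these orbits converges to $\nu$. See \cite{Zelditch,Roblin} for the case of finite area.

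A {\em pattern} of $\gamma$ is a subrectangle of $I\times J$ which contains exactly four lifts of $\gamma$, one in the interior of each side, with $x(N)<x(S)$ and $y(W)<y(E)$. Two patterns are {\em equivalent} if an element of $\Lambda$ takes one to the other.

\begin{proposition}\label{prop:closed}
There is $p'>0$ such that all but $o(|\GG(L)|)$ of the geodesics in $\GG(L)$ have at least $p'L$ pairwise inequivalent patterns, lying in the interiors of distinct cells.
\end{proposition}

\begin{proof}
Fix $\epsilon>0$. By equidistribution and Markov's inequality, there is a compact set $K\subset X$ such that, for large $L$, all but $\epsilon|\GG(L)|$ of the orbits spend at least half their time in $K$. On each such orbit choose at least $L/4$ points of $K$, pairwise at least $1$ apart along the orbit.

Let $n^-$ and $n^+$ be the stable and unstable horocycle subgroups. For each chosen point $w$, put
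$$\Omega(w)=\{w\,n^-(s)\,a_\tau\,n^+(e^{-L}s'):|s|,|\tau|,|s'|\le\epsilon_K\},$$
where $\epsilon_K>0$ is small and depends only on $K$. Then $\nu(\Omega(w))\ge c_Ke^{-L}$ for some $c_K>0$. For $z\in\Omega(w)$ and $0\le t\le L$,
\begin{equation}\label{eq:shadow}
d(za_t,wa_{t+\tau})=O(e^{-t}+e^{t-L}).
\end{equation}

The sets $\Omega(w)$, taken over all orbits and all chosen points, overlap with multiplicity $O_K(1)$. Indeed, fix a lift $\tilde z$ of $z$. If $z\in\Omega(w)$, then $w$ has a lift $\tilde w$ near $\tilde z$. The element of $\Lambda$ which translates $\tilde w$ once around its orbit takes $\tilde z$ to within bounded distance of $\tilde za_L$. There are $O_K(1)$ such elements. Each determines the lifted orbit, which leaves $O(1)$ choices for $\tilde w$.

Now suppose that $w\in\hat\gamma$, and that some $z\in\Omega(w)$ has at least $pL$ good cells. For $2\log L\le t\le L-2\log L$, the distance in \eqref{eq:shadow} is $O(L^{-2})$. The remaining parts of $\hat\gamma$ and of $za_{[0,L]}$ have length $O(\log L)$, so they come within $1/m$ of only $O(\log L)$ cells. Discard these cells.

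In every other good cell, $\hat\gamma$ has one crossing within $O(L^{-2})$ of each target. Any further crossing is within $O(L^{-2})$ of the boundary of the cell. So the cell contains a pattern of $\gamma$ in its interior, and both side lengths of this pattern are comparable to $1/m$.

Suppose $\alpha\in\Lambda$ takes one of these patterns to another. Comparing a vertex with its image, we can write $\alpha=g'a_tg^{-1}$ with $g,g'\in\widetilde T$. Then $\alpha$ multiplies one of the two side lengths by $O(e^{-|t|})$. Hence $|t|=O(1)$, and $\alpha$ belongs to a finite set depending only on $T$. It follows that $\gamma$ has at least $p'L$ inequivalent patterns in distinct cells, where $p'>0$ does not depend on $K$.

Finally, let $n$ be the number of orbits which spend half their time in $K$ and fail the conclusion. For these orbits, every point of every $\Omega(w)$ has fewer than $pL$ good cells. By Proposition~\ref{prop:good} and the bound on multiplicity, $nLe^{-L}=o(1)$. So the proportion of failures is at most $\epsilon+o(1)$, and $\epsilon$ was arbitrary.
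\end{proof}

\section{Volume of random geodesic complements}\label{sec:volume}

\subsection{Linear growth}

We now combine the last two sections.

\begin{theorem}[Linear Volume Theorem]\label{thm:linear}
Let $\Sigma$ be an orientable hyperbolic surface or orbifold of finite area. There are constants $C_1,C_2>0$ so that the proportion of primitive closed geodesics of length at most $L$ which satisfy
$$C_1\ell(\gamma)\le\vol(\gamma)\le C_2\ell(\gamma)$$
tends to $1$ as $L\to\infty$.
\end{theorem}

\begin{proof}
The upper bound holds for every finite collection of closed geodesics, by \cite{BPS}; for an orbifold, apply it in a finite manifold cover. For the lower bound it suffices to treat $\GG(L)$ as $L\to\infty$. We show that if $\gamma$ satisfies the conclusion of Proposition~\ref{prop:closed}, then
\begin{equation}\label{eq:goal}
\|T^1\Sigma-\hat\gamma\|\ge p'L/4-O(1).
\end{equation}

Suppose first that $\Sigma$ is closed. The geodesic flow is a transitive Anosov flow. Its orbit space is the universal cover of the space of oriented geodesics in $\HH^2$, foliated by the two endpoints. Fix once and for all a finite set $\Delta$ of closed orbits which kills perfect fits, and put $\Gamma=\{\hat\gamma\}$ and $\Gamma'=\Gamma\cup\Delta$.

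The orbits in $\Delta$ cross $T$ a bounded number of times, so all but $O(1)$ of our patterns contain no lift of $\Delta$. Each remaining pattern lifts to a toggle with all four vertices on $\Gamma$, and inequivalent patterns give distinct tetrahedra. So \eqref{eq:goal} follows from Theorem~\ref{thm:toggle}.

Now suppose that $\Sigma$ has cusps. Deform the metric so as to open the cusps into funnels. Let $\Sigma_0$ be the convex core, and let $\Sigma_1$ be its double. The geodesic $\gamma$ varies continuously and stays primitive, so its lift moves by an isotopy. Thus $T^1\Sigma-\hat\gamma$ is homeomorphic to the interior of $T^1\Sigma_0-\hat\gamma$. The other half of $T^1\Sigma_1$ is Seifert fibered, and so
$$\|T^1\Sigma_1-\hat\gamma\|=\|T^1\Sigma-\hat\gamma\|.$$

Let $H$ be a lift of $\Sigma_0$ to the universal cover of $\Sigma_1$, with stabilizer $\Lambda$. There is a $\Lambda$-equivariant monotone map $\pi$ from the circle at infinity of $\Sigma_1$ to that of $\Sigma$. It collapses the closed gaps of the limit set of $H$ to the parabolic points, and is injective elsewhere. A pattern $I_0\times J_0$ pulls back to the rectangle $\pi^{-1}(I_0)\times\pi^{-1}(J_0)$. This has four lifts of $\gamma$ on its sides, in the same relative position.

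Every geodesic in the new rectangle meets the interior of $H$, because $I_0$ and $J_0$ are disjoint. A lift of $\gamma$ which meets $H$ lies in $H$. So the new rectangle contains no further lifts of $\gamma$. For the same reason, an element of $\pi_1(\Sigma_1)$ taking one such rectangle to another preserves $H$. Hence inequivalent patterns remain inequivalent.

Fix a finite set $\Delta$ of closed orbits in $T^1\Sigma_1$ which kills perfect fits. Its intersection with the interior of $\Sigma_0$ determines finitely many geodesics of $\Sigma$, each of which is closed or runs from cusp to cusp. These cross the compact set $T$ finitely many times. If a pulled back rectangle contains a lift of $\Delta$, then the original pattern contains one of these crossings. So again only $O(1)$ patterns are lost, and Theorem~\ref{thm:toggle} for $T^1\Sigma_1$ gives \eqref{eq:goal}.
\end{proof}

\begin{remark}
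Some authors lift $\gamma$ to the projective tangent bundle. That complement is double covered by the complement in $T^1\Sigma$ of $\hat\gamma$ and its reverse. Its volume is therefore at least $\vol(\gamma)/2$, and the linear lower bound holds there too.
\end{remark}

\subsection{Further questions}

In the terminology of \cite{CM}, Theorem~\ref{thm:linear} says that volume is compressed at scale $\ell$. We have not shown that it is concentrated.

\begin{question}
Does $\vol(\gamma)/\ell(\gamma)$ converge in probability? If so, is the limit independent of $\Sigma$?
\end{question}

The arithmetic links of \cite{BrPS} are not covered by \S~\ref{sec:random}. However, Theorem~\ref{thm:toggle} reduces linear growth of their volumes to a counting problem.

\begin{question}
For the union of the modular geodesics of a given fundamental discriminant, is the number of inequivalent patterns at least a constant times the total length, once the discriminant is large?
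\end{question}

\end{document}
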